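\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\oM}{{\overline{\mathcal M}}}
\newcommand{\cM}{{\overline{M}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Symmetric differentials and the moduli of curves]{Symmetric differentials and the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for large $g$ every smooth projective variety birational to the moduli space $M_{g,n}$ of curves has big cotangent bundle. No level structure and no logarithmic poles are needed.

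We prove the same for every subvariety of $M_g$ of dimension at least a constant times $g/\log g$ that is not contained in a fixed proper closed subset.

The proof applies Bogomolov's inequality to the rank two bundle defined by a tangent vector. Poles along the boundary are cancelled using the recent slope bound of Bakker and Grushevsky, and poles over the curves with automorphisms are cancelled by a divisor that we obtain from Weil--Petersson volumes.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_{g,n}$ be the coarse moduli space of smooth complex curves of genus $g$ with $n$ marked points, let $\oM_g$ be the stack of stable curves, and let $\cM_g$ be its coarse space. We write $\lambda$ for the Hodge class, $\delta$ for the total boundary class, and $\kappa=12\lambda-\delta$; the class $\kappa$ is ample. For a smooth projective variety $Y$, let $P_Y\to Y$ be the bundle of lines in $T_Y$, and let $H$ be the dual of its tautological line bundle. The cotangent bundle $\Omega_Y$ is called {\it big} if $H$ is big, that is, if $h^0(Y,\Sym^k\Omega_Y)$ grows like $k^{2\dim Y-1}$. This property is birationally invariant. In this paper we establish it for the moduli space of curves and its large subvarieties.

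The general statement is Theorem~\ref{thm:main}. For the moduli spaces themselves it gives the following.

\begin{thm}\label{thm:big}
There is a $g_0$ such that for all $g\ge g_0$ and all $n\ge 0$, every smooth projective variety birational to $M_{g,n}$ has big cotangent bundle.
\end{thm}

A variety with big cotangent bundle is of general type \cite{cp}, while smooth surfaces of high degree in projective three-space show that the converse fails. For large $g$, Theorem~\ref{thm:big} thus strengthens the theorem of Harris, Mumford and Eisenbud \cite{hm,eh} that $M_g$ is of general type. To our knowledge, no smooth projective model of any $M_g$ was known to carry a non-zero symmetric differential of positive degree. These models are simply connected, so the construction of Brunebarbe, Klingler and Totaro \cite{bkt} does not apply to them.

The closest earlier results either allow poles or pass to a cover. Brunebarbe \cite{br1} proved that the logarithmic cotangent bundle is big in the presence of a generically immersive period map. In \cite{br2} he removed the poles for subvarieties of the moduli space of abelian varieties with a full level structure of level greater than $12g$, and so in particular for the corresponding covers of $M_g$; see also Cadorel \cite{cad}. In these works the poles are absorbed by the ramification of the cover along the boundary.

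\smallskip
In place of ramification we use the following recent result of Bakker and Grushevsky. It is the upper bound in their determination \cite{bg} of the order of magnitude of the slope of $\oM_g$.

\begin{thm}\label{thm:bg}
There is a constant $s$ such that for all large $g$ the class $s(\log g)^{-2}\lambda-\delta$ lies in the cone of effective divisors on $\oM_g$.
\end{thm}

This takes care of the boundary, but not of the singularities of $\cM_g$. Pluricanonical forms extend across a resolution of these singularities \cite{hm}. Symmetric differentials need not extend, already for a node of a surface \cite{bdo}. We therefore have to bound the poles caused by an arbitrary automorphism of a stable curve, and to find a single divisor that cancels all of them.

\medskip
This divisor is constructed in Section~2 by counting conditions, in the manner of Tai \cite{tai}. As in \cite{bg}, the numerical input is the growth of Weil--Petersson volumes. The count is Proposition~\ref{prop:count}. In Section~3 we bound the class $H$ from below by adapting Bogomolov's proof \cite{bog} of the inequality $c_1^2\le 4c_2$, using Moriwaki's relative form \cite{mor} of Bogomolov's inequality. This is Proposition~\ref{prop:class}, which includes the bound on the poles. The two results are combined in Theorem~\ref{thm:main}. We do not compute $g_0$.

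For the standard facts on stable curves, admissible covers, and the classes $\psi_i$ and $\kappa_a$ we refer to \cite{acg}. In particular, $\psi_i$, $\kappa_1$ and the log dualizing sheaf of the universal curve are nef. We assume $g\ge3$, and all constants implied by the symbol $O$ are absolute.

\section{Automorphisms, vanishing orders, and volumes}

Here we construct a divisor in the class $\kappa$ that vanishes to high order at the curves with automorphisms.

Let $\sigma$ be an automorphism of a stable curve $C$ of genus $g$. An irreducible component of $C$ is {\it fixed} if $\sigma$ is the identity on it, and {\it moved} otherwise. We attach the following data to $(C,\sigma)$.

\begin{itemize}
\item {\bf The size $m(\sigma)$.} This is the total degree of $\omega_C$ on the moved components. For large $k$ the trace of $\sigma$ on $H^0(\omega_C^k)$ is $(2g-2-m(\sigma))k$ plus a bounded term. Hence $m(\sigma)$ is locally constant in families of pairs $(C,\sigma)$.
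\item {\bf The quotient curves $Q_j$.} These are the components $Q_1,\ldots,Q_v$ of the quotient of the normalization of $C$ by $\sigma$. The preimage of $Q_j$ is a possibly disconnected $\ZZ/r_j\ZZ$-cover, and $r_j=1$ exactly for the fixed components. Let $h_j$ be the genus of $Q_j$. We mark on $Q_j$ the $n_j$ points lying under branches of nodes, and the $b_j$ remaining branch points. We set $x_j=2h_j-2+n_j+b_j$, which is positive.
\item {\bf The order $\ord_\sigma$.} Choose coordinates $z_i$ on the deformation space of $C$ with $\sigma^*z_i=e^{2\pi\sqrt{-1}\,w_i}z_i$ and $0\le w_i<1$. Give $z_i$ the weight $w_i$, and let $\ord_\sigma$ of a function be the least weight of a monomial occurring in it. This does not depend on the coordinates, since every monomial in an eigenfunction with eigenvalue $e^{2\pi\sqrt{-1}\,w}$ has weight congruent to $w$ modulo $1$.
\end{itemize}

Let $m_j$ be the degree of $\omega_C$ on the preimage of $Q_j$. The Riemann--Hurwitz formula gives
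\begin{equation}\label{eq:rh}
\frac{m_j}{r_j}\ \ge\ \max\left(2h_j-2+n_j,\ \frac{x_j}{2}-1,\ \frac1{42}\right).
\end{equation}
Since $n_j+b_j\le 3x_j$, it follows that
\begin{equation}\label{eq:small}
\sum_{r_j>1} r_j\,(x_j+n_j+b_j)=O(m(\sigma)).
\end{equation}

Next, let $V_{h,n}=\int_{\oM_{h,n}}e^{2\pi^2\kappa_1}$ be the Weil--Petersson volume, and put $x=2h-2+n$. Mirzakhani \cite[Lemma~3.2]{mir} showed that
$$
\int_{\oM_{h,n}}e^{2\pi^2\kappa_1}\prod\psi_i^{d_i}\le \frac{V_{h,n}}{\prod d_i!}
\qquad\mbox{and}\qquad V_{h,n+4}\le V_{h+1,n+2}.
$$
Mirzakhani and Zograf \cite{mz} showed that for fixed $n$, the volume $V_{h,n}$ is asymptotic to a positive constant times $(4\pi^2)^x(x-1)!/\sqrt h$. Therefore, uniformly in $h$ and $n$,
\begin{equation}\label{eq:vol}
V_{h,n}=O\left((4\pi^2)^x\,x!\right),\qquad (4\pi^2)^{2g-2}(2g-2)!=O(g^2V_{g,0}).
\end{equation}
Consider a product $\Psi=\prod_l(1-\eta_l\psi_{i_l})^{-1}$, where the $\eta_l\ge0$ have sum $\eta$ and the indices $i_l$ may repeat. Then
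\begin{align}
\int_{\oM_{h,n}}e^{2\pi^2\kappa_1}\,\Psi&=O\left(e^{\eta}(4\pi^2)^x\,x!\right),\label{eq:fixed}\\
\int_{\oM_{h,n}}\exp\Big(2\pi^2\kappa_1+3\sum_{a\ge1}2^a\kappa_a\Big)\Psi&\le e^{\eta+O(x)}\,x!.\label{eq:moved}
\end{align}
The first bound follows by expanding $\Psi$. For the second, replace each monomial $\kappa_{a_1}\cdots\kappa_{a_p}$ by $\prod\psi_{n+i}^{a_i+1}$ on $\oM_{h,n+p}$. This can only increase the integral, because a top intersection of nef classes does not decrease when a factor is replaced by a larger nef class. Only $p\le 2x$ contribute, so the integral is at most $e^{\eta}\sum_{p\le 2x}e^{O(p)}V_{h,n+p}/p!$, and (\ref{eq:vol}) applies.

\smallskip
Put $L=2\pi^2\kappa$. Our estimates concern only volumes of divisor classes, which are homogeneous and continuous, so we allow ourselves to speak of sections of $kL$. Thus $h^0(\oM_g,kL)\sim V_{g,0}\,k^{3g-3}$.

Let $\calZ$ be a component of the inertia stack of $\oM_g$, the smooth proper stack of pairs $(C,\sigma)$. The conormal bundle of $\calZ\to\oM_g$ is a sum $N=\bigoplus N_w$ of eigenbundles of weights $0<w<1$. Let $\Sym^{\le s}N$ be the part of its symmetric algebra of weight at most $s$. Filter functions first by $\ord_\sigma$ and then by ordinary degree in the normal coordinates. This shows that the requirement $\ord_\sigma>s$ along $\calZ$ imposes at most $h^0(\calZ,kL\otimes\Sym^{\le s}N)$ linear conditions on sections of $kL$. Accordingly we define
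$$
W(\calZ,\tau)=\limsup_{k\to\infty}\ k^{-(3g-3)}\,h^0(\calZ,kL\otimes\Sym^{\le k\tau}N).
$$

\begin{prop}\label{prop:count}
Let $m\ge1$ and $\theta\ge1$. The sum over all components $\calZ$ of size $m$ satisfies
$$
\sum_{\calZ}W(\calZ,\theta^2m)\le e^{O(\theta m)}\,g^{2-m/2}\,V_{g,0}.
$$
\end{prop}

\begin{proof}
Put $\tau=\theta^2m$, and let $(C,\sigma)$ be a general point of $\calZ$. No node of $C$ can be smoothed equivariantly, so every node lies on a moved component. By (\ref{eq:small}), the numbers $v$ and $\sum_j(r_j+n_j+b_j)$ are then $O(m)$. So is the sum of $r_j+r_{j'}$ over the $\sigma$-orbits of nodes, where $Q_j$ and $Q_{j'}$ lie under the two branches.

We begin with the weights $w_1,\ldots,w_t$ of $N$, listed with multiplicity. They are of two kinds.

Those of the first kind come from quadratic differentials on the components over a curve $Q_j$ with $r_j>1$. They are multiples of $1/r_j$. Each eigenspace consists of sections of a line bundle of degree at most $2x_j$ on $Q_j$, so each weight occurs at most $3x_j$ times. The product of their inverses is thus at most
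$$
\left(r_j^{r_j-1}/(r_j-1)!\right)^{3x_j}\le e^{3r_jx_j}.
$$

Those of the second kind come from the smoothing parameters of an orbit of $\mu\le\min(r_j,r_{j'})$ nodes. These $\mu$ weights are positive multiples of $1/(r_jr_{j'})$ and form an arithmetic progression with step $1/\mu$. Hence
\begin{equation}\label{eq:nodes}
\prod w_i^{-1}\le r_jr_{j'}e^{\mu}\qquad\mbox{and}\qquad\sum w_i^{-1}\le r_j^2\,r_{j'}
\end{equation}
for this orbit, and likewise with $j$ and $j'$ exchanged. Altogether,
\begin{equation}\label{eq:weights}
t=O(m)\qquad\mbox{and}\qquad\prod_{i=1}^t w_i^{-1}\le e^{O(m)}.
\end{equation}

\smallskip
Next we replace $N$ by a sum of line bundles. Up to the factor $(3g-3)!$, the number $W(\calZ,\tau)$ is the volume of a class on the weighted projective completion of the normal bundle of $\calZ$. This stack has trivial generic stabilizer, since automorphisms of stable curves act faithfully on deformation spaces. We may therefore compute $W$ on any smooth projective generically finite cover $Z'\to\calZ$, dividing by its degree.

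Choose $Z'$ so that the components and nodes of the general curve are labelled, and so that the covers of the $Q_j$ extend to admissible covers. In particular $Z'$ maps to $\prod_j\oM_{h_j,n_j+b_j}$. Let $K_j$ be the log dualizing sheaf of the universal curve over the $j$-th factor. Its pullback to the admissible cover is the log dualizing sheaf of that cover, which contains the pullback of the dualizing sheaf of the family of genus $g$ curves. Similarly, on $Z'$ the class $\kappa$ is at most $\sum_j r_j\kappa_1^{(j)}$, and the cotangent line at a branch of a node is at most the class $\psi$ at its image in $Q_j$.

On $Z'$, each $N_w$ is an extension of the bundles of the first kind by the line bundles of the second kind. Each of the latter is the product of the cotangent lines at the two branches of a node. A bundle of the first kind, of rank $R$, maps generically isomorphically to $\bigoplus_{i=1}^R p_i^*K_j^2$ by evaluation at $R$ general sections $p_i$.

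To obtain such sections, we choose independently for each weight of the first kind a general multisection of the universal curve in a large multiple of $K_j+\epsilon A$, with $A$ ample. We then enlarge $Z'$ to a cover of the fiber product of these multisections, averaging over its components if it is reducible. As $\epsilon\to0$, a factor $p_i^*K_j^a$ contributes $\kappa_a^{(j)}/x_j$ to any intersection number normalized by the degree.

The number of sections does not decrease when we pass to an associated graded bundle or to a larger bundle. So we may replace $N$ by a sum of nef line bundles $G_1,\ldots,G_t$ of weights $w_1,\ldots,w_t$. The class whose volume we need is then nef, and we obtain
\begin{align}
W(\calZ,\tau)&\le\frac{1}{\deg Z'}\,\prod_i w_i^{-1}\sum_{\alpha\in\ZZ_{\ge0}^t}\frac{\tau^{t+|\alpha|}}{(t+|\alpha|)!}\int_{Z'}e^L\prod_i\left(\frac{G_i}{w_i}\right)^{\alpha_i}\notag\\
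&\le\frac{e^{O(\theta m)}}{\deg Z'}\int_{Z'}e^L\prod_i\left(1-\frac{\theta G_i}{w_i}\right)^{-1}.\label{eq:W}
\end{align}
The first line is the integral of $\exp(L+\sum a_iG_i)$ over the simplex $a_i\ge0$, $\sum w_ia_i\le\tau$. The second uses (\ref{eq:weights}) and $\tau^l/l!\le\theta^le^{\tau/\theta}$.

\smallskip
We now bound this integral one factor $\oM_{h_j,n_j+b_j}$ at a time. The two ends of a node are separated by the coefficientwise inequality
$$
(1-\eta(\psi+\psi'))^{-1}\le(1-2\eta\psi)^{-1}(1-2\eta\psi')^{-1}.
$$
For a factor with $r_j=1$ we apply (\ref{eq:fixed}). By (\ref{eq:nodes}), the sum of the numbers $\eta$ over all such factors is $O(\theta m)$.

For a factor with $r_j>1$ there are at most $3r_jx_j$ weights of the first kind, and their contribution is coefficientwise at most
$$
\Big(1+\frac1{x_j}\sum_{a\ge1}(2\theta r_j)^a\kappa_a\Big)^{3r_jx_j}\le\exp\Big(3r_j\sum_{a\ge1}(2\theta r_j)^a\kappa_a\Big).
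$$
Divide every class of degree $a$ on this factor by $(\theta r_j^2)^a$. The dimension is at most $2x_j$, so this costs a factor of at most $(\theta r_j^2)^{2x_j}\le e^{O(\theta r_jx_j)}$. The integrand is now bounded by that of (\ref{eq:moved}). By (\ref{eq:nodes}), the sum of the numbers $\eta$ over all such factors is $O(m)$.

We conclude that the integrand of (\ref{eq:W}) may be replaced by the pullback of a class on $\prod_j\oM_{h_j,n_j+b_j}$ whose integral is at most
\begin{equation}\label{eq:type}
e^{O(\theta m)}\,(4\pi^2)^{2g-2}\prod_j x_j!.
\end{equation}

\smallskip
It remains to sum over $\calZ$. Labelling the curves $Q_j$, and on each of them the two kinds of marked points, gives a cover of an open part of $\calZ$ of degree $v!\prod n_j!\,b_j!$. Conversely, fix the $r_j$ and the labelled pointed curves $Q_j$, and put $\nu=\sum n_j$. To recover $(C,\sigma)$ we must choose three things:
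\begin{itemize}
\item the cyclic covers, in at most $\prod r_j^{x_j+2}\le e^{O(m)}$ ways;
\item an involution of the $\nu$ points, recording which fibers are glued together, in at most $e^{O(\nu)}\lceil\nu/2\rceil!$ ways;
\item the equivariant gluings, in at most $r_j$ ways for each orbit of nodes, and so in $e^{O(m)}$ ways in all.
\end{itemize}
There are $e^{O(m)}$ possibilities for $v$ and the numbers $r_j,n_j,b_j$. Fixing them, we are left to bound
$$
\Sigma=\frac{\lceil\nu/2\rceil!}{v!}\sum_{h_1,\ldots,h_v}\ \prod_j\frac{x_j!}{n_j!\,b_j!}.
$$

Put $a_j=\max(2h_j-2+n_j,0)$ and $c_j=\max(n_j-2,0)\le a_j$, and let $a$ and $c$ be their sums. The number $a_j$ leaves at most two choices for $h_j$. If $r_j=1$, then $b_j=0$ and $x_j=a_j=m_j$. If $r_j>1$, then $x_j!/b_j!\le2^{a_j+b_j}a_j!$, and $a_j\le m_j/2$ by (\ref{eq:rh}). In particular
$$
a\le 2g-2-m/2.
$$
Multinomial coefficients are supermultiplicative, so
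$$
\prod_j a_j!\ \le\ a!\cdot\frac{\prod c_j!}{c!}\cdot\frac{\prod(a_j-c_j)!}{(a-c)!}.
$$
For fixed $a$ the last factor sums to at most $3^v$, by induction from $\sum_i\binom{l}{i}^{-1}\le3$. Moreover $c_j!\le n_j!$. Finally $v+c\ge\max(v,\nu-v)\ge\nu/2$, so that $\lceil\nu/2\rceil!\le2^{v+c}\,v!\,c!$. These estimates give
$$
\Sigma\le e^{O(m)}\lfloor 2g-2-m/2\rfloor!\le e^{O(m)}\,g^{-m/2}\,(2g-2)!.
$$
Together with (\ref{eq:type}) and (\ref{eq:vol}), this proves the proposition.
\end{proof}

To apply this count, let $f:Y\to\cM_g$ be a morphism from a smooth projective variety, and suppose that the general point of $Y$ corresponds to a smooth curve without automorphisms. Then a dense open subset of $Y$ carries a family of curves. Let $E\subset Y$ be a prime divisor, with equation $y=0$ near a general point. After a base change $y=s^r$ the family extends to a stable one. The map $s\mapsto e^{2\pi\sqrt{-1}/r}s$ lifts to this extension and induces an automorphism $\sigma_E$ of the fibers over $s=0$. We define the effective $\QQ$-divisor
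$$
B_f=f^*\delta+\sum_E m(\sigma_E)\,E.
$$

A node on a fixed component of such a fiber has local equation $zz'=s^l$. By equivariance, $l$ is a positive multiple of $r$ if both branches lie on fixed components. If the second branch lies over a curve $Q_j$ with $r_j>1$, we call the node {\it mixed}. In that case $\sigma_E$ rotates this branch with order $r_j$, and $l$ is a positive multiple of $r/r_j$.

\begin{cor}\label{cor:divisor}
There is a constant $\gamma>0$ such that for all large $g$ there is an effective $\QQ$-divisor $D$ of class $\kappa$ on $\cM_g$ with
$$
f^*D\ \ge\ \gamma(\log g)^2B_f
$$
for every $f$ as above whose image is not contained in $D$.
\end{cor}

\begin{proof}
Take $\theta$ to be a sufficiently small constant times $\log g$. Then the bound of Proposition~\ref{prop:count} is at most $g^{2-m/4}V_{g,0}$, and for large $g$ its sum over $m\ge12$ is less than $V_{g,0}$. So for some $k$ there is a non-zero section of $kL$ with $\ord_\sigma\ge k\theta^2m(\sigma)$ whenever $m(\sigma)\ge12$. Rescale its divisor to a divisor $D_1$ of class $\kappa$.

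A coordinate of weight $w$ for $\sigma_E$ pulls back to a function whose order in $s$ is congruent to $rw$ modulo $r$, and so is at least $rw$. Therefore $\ord_Ef^*D_1\ge\theta^2m(\sigma_E)/2\pi^2$ if $m(\sigma_E)\ge12$.

If $0<m(\sigma_E)<12$, the fiber has both fixed and moved components, and hence a mixed node. By (\ref{eq:small}), $\ord_Ef^*\delta$ is then bounded below by a positive absolute constant. Thus $m(\sigma_E)=O(\ord_Ef^*\delta)$ in this case.

Since $12\lambda=\kappa+\delta$, Theorem~\ref{thm:bg} gives an effective $\QQ$-divisor $D_2$ of class $\kappa$ that contains $\delta$ with multiplicity at least a positive constant times $(\log g)^2$. We take $D=(D_1+D_2)/2$.
\end{proof}

\section{The positivity of the cotangent bundle}

We now compare the class $H$ with $\kappa$ and $B_f$, and then deduce the theorems. Pullbacks of divisor classes are omitted from the notation.

\begin{prop}\label{prop:class}
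There is an absolute constant $\beta$ with the following property. Let $f:Y\to\cM_g$ be a generically finite morphism from a smooth projective variety of positive dimension, whose general point corresponds to a smooth curve without automorphisms. Then for some integer $\rho\ge\frac13\dim Y$ the class
$$
\rho H-\left(\frac{\rho}{2g-2}\right)^2\kappa+\beta B_f
$$
is pseudoeffective on $P_Y$.
\end{prop}

\begin{proof}
A general point of $P_Y$ gives a curve $C$ and, up to scale, a non-zero Kodaira--Spencer class $\xi\in H^1(C,\omega_C^{-1})$. This class defines an extension
$$
0\to\calO_C\to V\to\omega_C\to0.
$$
If $V$ is semistable, we put $\rho=g-1$. Otherwise its maximal destabilizing subbundle is $\omega_C(-\Gamma)$ for an effective divisor $\Gamma$ of degree less than $g-1$, and we put $\rho=\deg\Gamma$. In the second case $\xi$ lies in the kernel of $H^1(\omega_C^{-1})\to H^1(\omega_C^{-1}(\Gamma))$. The union of these kernels over all $\Gamma$ of degree $\rho$ has dimension at most $2\rho$, so $\dim Y\le2\rho$. In both cases $\rho\ge\frac13\dim Y$. We set $u=\rho/(2g-2)\le\frac12$.

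\smallskip
Our first task is to extend $V$ over the degenerate fibers. Let $E_1,\ldots,E_p$ be the prime divisors of $Y$ whose general point corresponds to a singular curve or to a curve with automorphisms. Choose a generically finite cover $S\to P_Y$, with $S$ smooth and projective, over which the family extends to a stable family $\calC\to S$. We may assume that the ramification index is even along every divisor dominating some $P_Y|_{E_i}$.

Let $\calX\to\calC$ be a resolution that is minimal over the codimension one points of $S$, and let $\pi:\calX\to S$ be the projection. Let $\omega$ be the pullback of $\omega_{\calC/S}$. It is nef, and over codimension one points it is the relative dualizing sheaf of $\pi$.

For each prime divisor $F\subset S$ we will choose a divisor $\Pi_F$ on $\calX$ lying over $F$, with the following property at the generic point of $F$:
\begin{equation}\label{eq:regular}
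\langle q,\xi\rangle\mbox{ is regular for every section $q$ of }\pi_*\left(\omega^2(-\Pi_F)\right).
\end{equation}
Here $\xi$ is a local generator of $H^{-1}$ and the pairing is Serre duality. If the image of $F$ in $P_Y$ has codimension at least two, we take a large enough multiple of $\pi^*F$. If the image is a divisor other than the $P_Y|_{E_i}$, we take $\Pi_F=0$.

Suppose then that $F$ dominates $P_Y|_E$, where $E=E_i$. Near a general point of $F$ the map $S\to P_Y$ is given by $y=s^r$ with $r$ even, and the generator $\sigma$ of its deck group acts on $\calC$, inducing $\sigma_E$. A node $zz'=s^l$ is replaced in $\calX$ by a chain of rational curves, which puts its two branches at distance $l$ in the dual graph. We give $\Pi_F$ the following multiplicities:
\begin{itemize}
\item $0$ on the fixed components;
\item $r$ on the moved components, and on the chains with both ends moved;
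\item $\min(r,ki)$ on a curve of any other chain, where $i$ is its distance to the nearest fixed end. Here $k=2$ if both ends are fixed, and $k=r_j$ for a mixed node.
\end{itemize}
By the description of $l$ preceding Corollary~\ref{cor:divisor}, the value $r$ is attained on every chain, counting its ends.

We verify (\ref{eq:regular}). Since $\Pi_F$ is $\sigma$-invariant, we may assume that $q$ is an eigenvector. Thus $q=s^aq_0$, with $0\le a<r$ and $q_0$ an invariant meromorphic section. The order of $q_0$ along a moved component is at least $r-a>0$. Along a fixed component its order is divisible by $r$ and at least $-a$, and hence non-negative. As $\calC$ is normal, $q_0$ is a regular section of $\omega_{\calC/S}^2$. Moreover, $q_0$ vanishes at every node over $F$. Otherwise $q$ would have order exactly $a<r$ along the whole corresponding chain and both of its ends.

Now lift $\xi$ to a local vector field on $P_Y$. Then $y\xi$ lifts to a logarithmic vector field on $S$, whose restriction to $F$ is a multiple of $s\partial_s$. Its Kodaira--Spencer class is a regular section of $T_{\oM_g}(-\log\delta)$, the dual of $\pi_*\omega^2$. Along $F$ this class is a combination of the fields $t\partial_t$, where $t$ runs over the smoothing parameters of the nodes. These fields pair with a quadratic differential by taking its residues at the nodes. Hence $\langle q_0,y\xi\rangle$ is regular and vanishes along $F$. It is also $\sigma$-invariant, so it is divisible by $s^r=y$. This proves (\ref{eq:regular}).

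On a surface in $\calX$ lying over a general curve transverse to $F$ we have
\begin{equation}\label{eq:Pi}
\omega\cdot\Pi_F=r\,m(\sigma_E),\qquad -\Pi_F^2=r\cdot O(\ord_EB_f).
\end{equation}
Indeed, $-\Pi_F^2$ is the sum of the squares of the differences between adjacent multiplicities. A node with both branches fixed contributes $4r\le4l$. A mixed node contributes $r\,r_j$, and these terms are summed using (\ref{eq:small}).

Put $\Pi=\sum\Pi_F$. By relative duality over the local ring of $F$, condition (\ref{eq:regular}) says that $\xi$ comes from $R^1\pi_*(\omega^{-1}(\Pi))$. So outside a subset of codimension two in $S$, the generic extension extends to
$$
0\to H\otimes\calO(\Pi)\to\calV\to\omega\to0.
$$
After blowing up $\calX$ over that subset, we may extend $\calV$ to a vector bundle on all of $\calX$. The subset plays no role in computing divisor classes on $S$.

\smallskip
Write $\ge$ between divisor classes on $S$ when the difference is pseudoeffective. Moriwaki's theorem \cite[Theorem~A]{mor} implies that
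\begin{equation}\label{eq:moriwaki}
\pi_*(4c_2-c_1^2)\ge0
\end{equation}
for every rank two bundle on $\calX$ that is semistable on the geometric generic fiber. Applying this to a sum of two line bundles gives $-\pi_*(\Lambda^2)\ge0$ for every $\QQ$-divisor $\Lambda$ of degree zero on the generic fiber. We claim that
\begin{equation}\label{eq:claim}
\rho H\ \ge\ u^2\kappa-u\,\pi_*(\omega\cdot\Pi)+\tfrac14\pi_*(\Pi^2).
\end{equation}
If $V$ is semistable, then (\ref{eq:moriwaki}) for $\calV$ reads $-\pi_*\left((\omega-H-\Pi)^2\right)\ge0$. This is (\ref{eq:claim}) with $u=\frac12$.

Otherwise, the destabilizing subbundle is defined over the function field of $S$. Its saturation in $\calV$ is a line bundle, equal to $\omega(-\Gamma)$ over the codimension one points of $S$, where $\Gamma$ is now an effective divisor of relative degree $\rho$. The inclusion of this line bundle vanishes in codimension at least two. Its zero scheme has class
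$$
c_2(\calV)-(\omega-\Gamma)(H+\Pi+\Gamma)=\Gamma\cdot(H+\Pi)-(\omega-\Gamma)\cdot\Gamma,
$$
and the pushforward of this class is effective. In terms of $\Lambda=\Gamma-u\omega+\frac12\Pi$, this says that
\begin{align*}
\rho H\ \ge\ {}&u^2\kappa-u\,\pi_*(\omega\cdot\Pi)+\tfrac14\pi_*(\Pi^2)\\
&+(1-2u)\,\pi_*(\omega\cdot\Gamma)-\pi_*(\Lambda^2).
\end{align*}
Both terms on the second line are pseudoeffective, since $\omega$ is nef and $\Lambda$ has relative degree zero. So (\ref{eq:claim}) holds in this case too.

Finally, push (\ref{eq:claim}) forward to $P_Y$ and divide by the degree of $S\to P_Y$. The divisors $F$ whose image has codimension at least two disappear. By (\ref{eq:Pi}), the others contribute at most a constant multiple of $B_f$.
\end{proof}

The main theorem follows by combining this with Corollary~\ref{cor:divisor}.

\begin{thm}\label{thm:main}
There are constants $A$ and $g_0$ such that for every $g\ge g_0$ there is a proper Zariski closed subset $Z_g\subset M_g$ with the following property. Let $Y$ be a smooth projective variety with a generically finite rational map to $M_g$ whose image is not contained in $Z_g$. If
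$$
\dim Y\ \ge\ \frac{Ag}{\log g},
$$
then $\Omega_Y$ is big.
\end{thm}

\begin{proof}
Let $Z_g$ be the union of the locus of curves with automorphisms and the support in $M_g$ of the divisor $D$ of Corollary~\ref{cor:divisor}. After blowing up $Y$ we have a morphism $f:Y\to\cM_g$. By Proposition~\ref{prop:class} and Corollary~\ref{cor:divisor}, the class
$$
\rho H-\left(\frac{\rho^2}{(2g-2)^2}-\frac{\beta}{\gamma(\log g)^2}\right)\kappa
$$
is pseudoeffective on $P_Y$. Since $\rho\ge Ag/(3\log g)$, the expression in parentheses is positive as soon as $A^2>36\beta/\gamma$. Thus $H-\epsilon\kappa$ is pseudoeffective for some $\epsilon>0$.

On the other hand, $\kappa$ is big on $Y$ and $H$ is relatively ample, so $H+k\kappa$ is big for large $k$. The class $H$ is a positive combination of these two classes, and is therefore big.
\end{proof}

An exceptional set is necessary, as the hyperelliptic locus is unirational of dimension $2g-1$. We do not know whether the hypothesis on $\dim Y$ can be removed.

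\begin{proof}[Proof of Theorem~\ref{thm:big}]
For $n=0$ this is Theorem~\ref{thm:main}, since $3g-3\ge Ag/\log g$ for large $g$.

For $n>0$, choose smooth projective models $Y$ of $M_{g,n}$ and $Y_0$ of $M_g$, with a morphism $Y\to Y_0$ whose general fiber is $C^n$. Let $A_0$ be ample on $Y_0$. By the case $n=0$, some $\Sym^k\Omega_{Y_0}(-A_0)$ has a non-zero section. Its pullback shows that $kH-A_0$ is effective on $P_Y$.

The restriction of $\Omega_Y$ to a general fiber is an extension of $\Omega_{C^n}$ by a trivial bundle. It is therefore nef, with top Segre number $(2g-2)^n>0$. So $H$ is big on the general fiber of $P_Y\to Y_0$, and $H+lA_0$ is big for large $l$. Adding $l(kH-A_0)$, we see that $H$ is big.
\end{proof}

\end{document}
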